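\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{lm}{Lemma}
\newtheorem{tm}{Theorem}

\newcommand{\proj}{\mathbf P}
\newcommand{\rarr}{\rightarrow}
\newcommand{\oh}{{\mathcal{O}}}
\newcommand{\com}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\SO}{\mathbf{SO}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\PGL}{\mathbf{PGL}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Spec}{\operatorname{Spec}}

\newcommand{\bpf}{\noindent {\em Proof.} }
\newcommand{\epf}{\qed \vspace{+10pt}}

\begin{document}
\begin{center}{\bf Division Algebras of Degree $p^2$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{center}{}
\end{center}

\pagestyle{plain}
\setcounter{section}{-1}
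\section{\bf{Introduction}}

Let $\G$ be a linear algebraic group over $\com$. Algebraic cycles on
the classifying space $B\G$ are studied on the quotients $W/\G$, where
$W$ is a nonempty invariant open subset of a representation and
$W\rarr W/\G$ is a principal bundle ([T]). Every $\G$-torsor over a
field containing $\com$ is a fiber of this bundle. The geometry of
$W/\G$ is therefore tied to the problem of finding a normal form for
torsors.

Quadratic forms can be diagonalized, and the Chow rings of the
orthogonal groups are known. The first difficult case, $\SO(4)$, was
settled in [P], and $\SO(2k)$ in [Fi]. The torsors of $\PGL(n)$ are the
central simple algebras of degree $n$. The simplest of these are the
{\em symbol algebras} $(a,b)_n$, with generators $X,Y$ and relations
$$X^n=a, \qquad Y^n=b, \qquad XY=\zeta_n YX,$$
where $\zeta_n$ is a primitive $n$-th root of unity. If $n=p$ is prime,
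every algebra becomes a symbol algebra over a field extension of degree
prime to $p$. Such extensions lose no $p$-primary information about
cycles or Galois cohomology. The Chow ring of $\PGL(p)$ is described in
[V].

The next degree is $p^2$. Here an extension of degree prime to $p$ makes
the algebra a crossed product with group $\Z/p\times \Z/p$, but in
general not a symbol algebra ([RS]). Its Brauer class is a product of
symbols by the theorem of Merkurjev and Suslin, which does not say how
many are needed. In this paper, a normal form for the Brauer class is
found for every prime $p$.

\begin{tm}
\label{one}
Let $F$ be a field containing a primitive $p^2$-th root of unity, and
let $A$ be a central simple $F$-algebra of degree $p^2$. There is a
finite extension $F'/F$ of degree prime to $p$ over which $A$ is Brauer
equivalent to a product
$$(a_0,b_0)_{p^2}\otimes (a_1,b_1)_p\otimes \cdots \otimes
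(a_{p-1},b_{p-1})_p.$$
\end{tm}

\noindent
For $p=2$, the result holds with $F'=F$ by Lorenz, Reichstein, Rowen,
and Saltman [LRRS] (see also [RST]). For $p=3$, Matzri [Ma1] obtained a
product of three symbols of degree $9$ and one of degree $3$. For
$p\geq 5$, the best earlier bound known to us is $2(p^{p^2}-1)$ symbols,
valid when $F\supset\com$. It comes from combining [Ma2] with
Merkurjev's theorem that the essential $p$-dimension of $\PGL(p^2)$ is
$p^2+1$ ([Me2]). Thus the generic algebra of degree $p^2$ requires
$p^2+1$ parameters even after extensions of degree prime to $p$. By
Theorem \ref{one}, its Brauer class requires at most $2p$.

The proof deforms $A$ through algebras of degree $p^2$ while keeping the
class of $A^{\otimes p}$ fixed. It therefore also applies to the groups
whose torsors are the algebras of degree $p^2$ and exponent dividing
$p$.

\begin{tm}
\label{two}
Let $\G=\GL(p^2)/\mu_d$, where $\gcd(d,p^2)=p$. Let $X$ be a smooth
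projective compactification of $W/\G$. Then the degree map
$$\CH_0(X_K)\rarr \Z$$
is an isomorphism for every field $K\supset \com$.
\end{tm}

\noindent
Hence, the unramified cohomology of $\com(W)^{\G}$ vanishes in all
positive degrees ([Me1]). Vanishing was known in degrees at most $3$
(see [Me3]). The conclusion of Theorem \ref{two} is a birational
invariant. Taking $W$ in the space of forms of degree $d\geq 3$, we find
that smooth projective models of the moduli space of hypersurfaces of
degree $d$ in $\proj^{p^2-1}$ have an integral decomposition of the
diagonal. Cubics in $\proj^8$ are an example. If $p=2$, the derived
group of $\G$ is $\SO(6)$, and the theorem follows from Albert's
decomposition into quaternion algebras. If $p$ is odd, the generic
algebra of degree $p^2$ and exponent $p$ is indecomposable ([K]).

Two earlier ideas are used. The construction of a second subfield in
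section \ref{twist} is that of Rowen and Saltman [RS]. The method of
finding rational points by computing degrees modulo $p$ on a tower of
projective bundles is modeled on Rost's chain lemma [R]. In Rost's
tower, the algebra is fixed and its generators vary. Here the algebra is
changed by a symbol at each stage, and each change supplies a parameter
for solving one equation of degree divisible by $p$.

Several questions are left open. The extension $F'/F$ is not removed,
and the number $p-1$ is not shown to be minimal for odd $p$. The
argument does not cover degree $p^3$. Theorem \ref{two} determines
neither the full Chow ring of $\G$ nor whether $W/\G$ is stably
rational.

\section{\bf{Special Fields}}
\label{special}

Fix a primitive $p^2$-th root of unity $\zeta_{p^2}\in F$, and let
$\zeta=\zeta_p=\zeta_{p^2}^p$. The characteristic of $F$ is not $p$.
Brauer equivalence is denoted by $\sim$. Standard facts about central
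simple algebras can be found in [GS]. In particular, symbols are
bimultiplicative in the Brauer group,
\begin{equation}
\label{power}
(a,b^p)_{p^2}\sim (a,b)_p,
\end{equation}
and an algebra of degree $p$ or $p^2$ with a cyclic maximal subfield is
a symbol algebra.

A field is {\em $p$-special} if the degree of each of its finite
extensions is a power of $p$. Take the fixed field of a Sylow pro-$p$
subgroup of the absolute Galois group of $F$. Its perfect closure is
$p$-special and is a union of finite extensions of $F$ of degree prime
to $p$. A Brauer equivalence over the union holds over one of these
extensions. So it suffices to prove Theorem \ref{one} for $p$-special
fields. {\em Until the end of section \ref{degree}, $F$ is $p$-special.}

Every extension of $F$ of degree $p$ is then cyclic, so every
$F$-algebra of degree $p$ is a symbol algebra. By (\ref{power}), an
$F$-algebra of degree $p^2$ which is not a division algebra is also a
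symbol algebra.

A {\em model} is a connected, smooth, projective $F$-scheme. A
{\em rational point} is an $F$-point. A zero-cycle whose support
contains no rational point has degree divisible by $p$.

\begin{lm}
\label{alter}
Let $B$ be a model, and let $E/F(B)$ be a finite extension of degree
prime to $p$. Let finitely many $E$-points of projective spaces be
given. There is a model $B'$ with a dominant, generically finite
morphism $B'\rarr B$ of degree prime to $p$, such that $F(B')\supset E$
and the given points extend to morphisms on $B'$.
\end{lm}
\bpf
Choose an integral projective $F$-scheme $Y$ with function field $E$.
After passing to the closure of a graph, we may assume the maps to $B$
and to the projective spaces are morphisms on $Y$. Since $p$ is
invertible in $F$, Gabber's theorem ([ILO], Exp. X, Theorem 2.1)
provides a projective alteration of $Y$ of degree prime to $p$ which is
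smooth over a finite extension of $F$ of degree prime to $p$. That
extension is $F$ itself. Let $B'$ be a component of degree prime to $p$
over $Y$. In characteristic $0$, a resolution of $Y$ suffices.
\epf

\begin{lm}
\label{zero}
Let $\MM_1,\ldots,\MM_m$ be line bundles on a model $B$ of dimension
$m$. Suppose the degree of $c_1(\MM_1)\cdots c_1(\MM_m)$ is prime to
$p$. Let $\sigma_i$ be a rational section of $\MM_i$ (possibly zero)
which is regular at every rational point. Then $\sigma_1,\ldots,\sigma_m$
have a common zero in $B(F)$.
\end{lm}
\bpf
The polar divisor $P_i$ of $\sigma_i$ has no rational points. Every
intersection number involving $P_i$ is therefore divisible by $p$.
Hence, the top Chern class of $\bigoplus \MM_i(P_i)$ has degree prime to
$p$. This class is represented by a cycle on the zero scheme of the
regular section $(\sigma_1,\ldots,\sigma_m)$, whatever the dimension of
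that scheme ([F], 14.1). So the zero scheme has a rational point, which
lies on none of the $P_i$.
\epf

Let $q$ be a rational point of a model $B$. A choice of local parameters
$\tau_1,\ldots,\tau_m$ at $q$ embeds $F(B)$ and the completed local ring
$\widehat{\oh}_{B,q}$ in the field
$$\Omega=\bigcup_{N\geq 1} F((\tau_1^{1/N}))\cdots((\tau_m^{1/N})).$$
The field $\Omega$ has a henselian valuation $v$ with value group $\Q^m$
and residue field $F$. The valuation ring dominates $\oh_{B,q}$.

\begin{lm}
\label{spec}
Every central simple $\Omega$-algebra of degree $p$ or $p^2$ is obtained
by extension of scalars from an $F$-algebra, unique up to isomorphism.
Symbol algebras are obtained from symbol algebras.
\end{lm}
\bpf
By Hensel's lemma, each element of $\Omega^*$ is the product of an
element of $F^*$ and a $p^2$-th power. This proves the second claim. By
the Merkurjev--Suslin theorem, every Brauer class over $\Omega$ killed
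by $p^2$ then comes from $F$. A central division algebra remains a
division algebra over a field of Laurent series, hence over $\Omega$.
Extension from $F$ to $\Omega$ therefore preserves the index, and the
first claim follows.
\epf

Let $D$ be a central simple $F(B)$-algebra of degree $p^2$. The
{\em specialization} $D_q$ is the $F$-algebra satisfying
$$D_q\otimes_F\Omega\cong D\otimes_{F(B)}\Omega.$$
Its dependence on the local parameters will not matter. Lemma \ref{spec}
has the following consequences:
\begin{enumerate}
\item[(a)] If $D\otimes\Omega$ is not a division algebra, or has a
cyclic maximal subfield, then $D_q$ is a symbol algebra.
\item[(b)] If $D\otimes\Omega$ has a central simple subalgebra of degree
$p$, then $D_q$ is the tensor product of two symbol algebras of degree
$p$.
\end{enumerate}

\section{\bf{Twisted Algebras}}
\label{twist}

Let $E$ be an extension of $F$, and let $D$ be a central division
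algebra of degree $p^2$ over $E$. Let $z\in D\setminus E$ satisfy
$z^p=b\in E$. Conjugation by $z$ defines a $\Z/p$-grading of $D$:
$$D_i=\{\,\delta\in D \ : \ z\delta=\zeta^i \delta z\,\}.$$
Let $s$ be an indeterminate and let $t=s^p$. The {\em twist} of $D$
along $z$ is the $E(t)$-subalgebra
$$D(z)=\bigoplus_{i=0}^{p-1} D_i\otimes_E s^iE(t)\ \subset\
D\otimes_E E(s).$$

\begin{lm}
\label{tw}
$D(z)$ is a central division algebra of degree $p^2$ over $E(t)$. It
becomes isomorphic to $D$ over $E((t-1))$, and
$$D(z)\sim D\otimes (b,t)_p.$$
\end{lm}
\bpf
We have $D(z)\otimes_{E(t)} E(s)=D\otimes_E E(s)$, so $D(z)$ is central
simple of degree $p^2$. Since $t$ is a $p$-th power in $E((t-1))$, the
algebras $D(z)$ and $D$ are isomorphic over that field. In particular,
$D(z)$ is a division algebra.

Let $X,Y$ be the generators of $(b,t)_p$. The substitution
$s\mapsto Y$ embeds $D(z)$ in $D\otimes(b,t)_p$. The centralizer of the
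image is central simple of degree $p$ and contains $z\otimes X^{-1}$.
This element is not a scalar, and its $p$-th power is $1$. The
centralizer thus has zero divisors and is split.
\epf

Assume now that the algebra $A$ of Theorem \ref{one} is a division
algebra. Since the absolute Galois group of $F$ is a pro-$p$ group, a
maximal subfield of $A$ contains a field $L$ of degree $p$ over $F$. Fix
$L$ and write
$$L=F(x),\qquad x^p=a\in F^*.$$
For an extension $E/F$, let $L_E=L\otimes_F E$, and let
$N:L_E\rarr E$ be the norm.

A {\em marking} of a central division algebra $D$ of degree $p^2$ over
$E$ is a pair of elements $x,y\in D$ satisfying
$$x^p=a,\qquad xy=\zeta yx,\qquad y^p\notin E.$$
The subfield $E(x)$ is identified with $L_E$. The element $x$ commutes
with $y^p$ but not with $y$. Hence, both inclusions in
$$E\subset E(y^p)\subset E(y)$$
are strict, and both extensions have degree $p$. Let
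\begin{equation}
\label{minpol}
g(T)=T^p+g_1T^{p-1}+\cdots+g_p
\end{equation}
be the minimal polynomial of $y^p$ over $E$. Then $g(T^p)$ is the
reduced characteristic polynomial of $y$, and
\begin{equation}
\label{const}
g_p=\pm\Nrd(y).
\end{equation}
A marked division algebra remains one after a finite extension of $E$ of
degree prime to $p$.

If $g_1=\cdots=g_{p-1}=0$, then $E(y)$ is a cyclic maximal subfield.
These are the equations to be solved. Their degrees in $y$ are all
divisible by $p$, so B\'ezout's theorem in $A$ itself is of no use.

\begin{lm}
\label{mark}
$A$ has a marking.
\end{lm}
\bpf
By the Skolem--Noether theorem, there is $y\in A^*$ with $xy=\zeta yx$.
Suppose $y^p\in F$. Then $x$ and $y$ generate a symbol algebra of degree
$p$. Its centralizer is another symbol algebra, and so contains an
element $z\notin F$ with $z^p\in F$. The powers $1,z,\ldots,z^{p-1}$ are
linearly independent and $p\neq 0$ in $F$. Hence, $(1+z)^p\notin F$, and
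$x,\ y(1+z)$ is a marking.
\epf

Let $x,y$ be a marking of $D$. The extension $E(y^p)/E$ is separable of
degree $p$. It becomes cyclic over the fixed field of a Sylow
$p$-subgroup of the Galois group of its normal closure. So, after an
extension of $E$ of degree prime to $p$,
\begin{equation}
\label{zdef}
E(y^p)=E(z),\qquad z^p\in E^*.
\end{equation}
The element $z$ commutes with $x$ and $y$. Therefore $x\notin E(z)$, and
$E(x,z)$ is a Galois extension of $E$ with group $\Z/p\times\Z/p$. By
the Skolem--Noether theorem, there is $u\in D^*$ with
\begin{equation}
\label{udef}
xu=ux,\qquad zu=\zeta uz.
\end{equation}
The centralizer $C$ of $x$ in $D$ has degree $p$ over its center $L_E$.
It is generated over $L_E$ by the non-commuting elements $z$ and $u$.
Since $u^p$ commutes with both,
\begin{equation}
\label{cdef}
c=u^p\in L_E^*.
\end{equation}
For $1\leq k\leq p-1$, choose $k'$ with $kk'\equiv 1 \pmod p$, and let
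$z_k=z^{k'}$. Then $z_ku^k=\zeta u^kz_k$.

\begin{lm}
\label{step}
The elements $x$ and $y'=y(1-su^k)$ form a marking of $D(z_k)$, and
$$\Nrd(y')=\Nrd(y)\cdot N(1-tc^k).$$
\end{lm}
\bpf
In the grading defined by $z_k$, the elements $x$ and $y$ have degree
$0$, and $u^k$ has degree $1$. So $x,y'\in D(z_k)$. By (\ref{udef}),
$xy'=\zeta y'x$. The element $(y')^p$ is a polynomial in $s$ with
constant term $y^p\notin E$, so it is not central.

The reduced norm may be computed in $D\otimes E(s)$. The element
$u^k\in C$ is conjugate in $C$ to $\zeta u^k$, and its $p$-th power is
$c^k$. Its reduced characteristic polynomial in $C$ is thus $T^p-c^k$.
Therefore,
$$\Nrd_D(1-su^k)=N\big(\Nrd_C(1-su^k)\big)=N(1-tc^k).$$
The formula follows.
\epf

\section{\bf{Degree Calculations}}
\label{degree}

The division algebra $A$ and the subfield $L$ remain fixed. A {\em chain
of length $m$} is a sequence of fields and algebras
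$$(E_0,A_0)=(F,A),\ \ (E_1,A_1),\ \ \ldots,\ \ (E_m,A_m)$$
with the following property. For each $j<m$, there is a finite extension
$E_j'/E_j$ of degree prime to $p$ such that $E_{j+1}=E_j'(t)$, with $t$
a new indeterminate, and $A_{j+1}$ is a twist of $A_j\otimes E'_j$.

An $F$-algebra $A'$ is {\em reached in $m$ steps} if it is a
specialization of $A_m\otimes F(B)$, for some chain of length $m$ and
some model $B$ with $F(B)$ finite over $E_m$. In this case, by Lemmas
\ref{spec} and \ref{tw}, there are $a_i,b_i\in F^*$ with
\begin{equation}
\label{reach}
A\sim A'\otimes(a_1,b_1)_p\otimes\cdots\otimes(a_m,b_m)_p.
\end{equation}
We will show that at least one of the following statements holds:
\begin{enumerate}
\item[(I)] A symbol algebra of degree $p^2$ is reached in $p-1$ steps.
\item[(II)] A tensor product of two symbol algebras of degree $p$ is
reached in at most $p-2$ steps.
\end{enumerate}

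Let $B$ be a model with function field $E$, and let $l\in L_E^*$. A
{\em frame} for $l$ is a line bundle $\LL$ on $B$ together with a map
$$\LL\rarr L\otimes_F\oh_B$$
which has image $E\cdot l$ at the generic point and is nonzero on the
fiber at every rational point. Frames pull back along dominant morphisms
of models. If $\LL$ and $\LL'$ are frames for $l$ and $l'$, then
multiplication in $L$ makes $\LL\otimes\LL'$ a frame for $ll'$. Indeed,
the fiber of $L\otimes\oh_B$ at a rational point is the field $L$, which
has no zero divisors.

\begin{lm}
\label{tower}
Suppose {\em (II)} fails. For each $0\leq j\leq p-1$, there exist a
chain of length $j$, a model $B_j$ of dimension $j$ with function field
$E_j$, a marking $x,y_j$ of $A_j$, and an element $l_j\in L_{E_j}^*$
with a frame $\LL_j$, satisfying:
\begin{enumerate}
\item[(i)] $\Nrd(y_j)\in F^*\cdot N(l_j)$.
\item[(ii)] The degree of $c_1(\LL_j^{-1})^j$ is prime to $p$.
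\end{enumerate}
\end{lm}
\bpf
For $j=0$, take $B_0=\Spec F$, the marking of Lemma \ref{mark}, and
$l_0=1$. Suppose the data have been constructed for some $j\leq p-2$.
Over an extension of $E_j$ of degree prime to $p$, choose $z$, $u$, and
$c$ as in (\ref{zdef}--\ref{cdef}) for the marking $x,y_j$. By Lemma
\ref{alter}, there is a model $B'\rarr B_j$ of degree prime to $p$ whose
function field $E'$ contains this extension, and on which $c$ defines a
morphism
$$B'\rarr\proj(L)\cong\proj^{p-1}.$$
The pull-back $\CC$ of the tautological sub-bundle is a frame for $c$.
Hence, $\CC^k$ is a frame for $c^k$.

Let $1\leq k\leq p-1$ and let $q\in B'(F)$. We claim the image of the
fiber of $\CC^k$ at $q$ is not the line $F\cdot 1\subset L$. Otherwise,
$$c^k=\lambda e,\qquad \lambda\in (E')^*,\quad e\in L\otimes\oh_{B',q},
\quad e(q)=1.$$
By Hensel's lemma, $e=f^p$ for some
$f\in L\otimes\widehat{\oh}_{B',q}\subset L_\Omega$. The subfield
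$L_\Omega$ of $A_j\otimes\Omega$ commutes with $z$ and $u$. So
$u'=u^kf^{-1}$ satisfies
$$(u')^p=\lambda,\qquad z_ku'=\zeta u'z_k.$$
Thus $z_k$ and $u'$ generate a symbol subalgebra of degree $p$ in
$A_j\otimes\Omega$. By (b), statement (II) holds, contrary to
assumption. The claim is proved.

By the claim, the sum map
$$\oh\oplus\CC^k\rarr L\otimes\oh$$
is injective on the fiber at every rational point of $B'$. Let
$$\rho:B_{j+1}=\proj(\oh\oplus\CC^k)\rarr B'$$
be the bundle of lines. Its function field is $E'(t)$, where the generic
line is spanned by $(1,-tc^k)$. The composition
$$\oh(-1)\rarr\rho^*(\oh\oplus\CC^k)\rarr L\otimes\oh$$
is then a frame for $1-tc^k$. Define
$$A_{j+1}=(A_j\otimes E')(z_k),\qquad y_{j+1}=y_j(1-su^k),$$
$$l_{j+1}=l_j(1-tc^k),\qquad \LL_{j+1}=\LL_j\otimes\oh(-1),$$
where $\LL_j$ has been pulled back. By Lemma \ref{step}, the pair
$x,y_{j+1}$ is a marking and (i) holds.

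It remains to choose $k$ so that (ii) holds. Let $h=c_1(\LL_j^{-1})$ and
$\gamma=c_1(\CC^{-1})$ on $B'$, and let $\eta=c_1(\oh(1))$. The Segre
classes of $\oh\oplus\CC^k$ are
$$\rho_*(\eta^{i+1})=(k\gamma)^i,\qquad i\geq 0.$$
Therefore,
\begin{equation}
\label{poly}
\int_{B_{j+1}}(h+\eta)^{j+1}=
\sum_{i=0}^{j}\binom{j+1}{i+1}\,k^i\int_{B'}h^{j-i}\gamma^i.
\end{equation}
The model $B'$ and the classes $h,\gamma$ do not depend on $k$. So the
right side of (\ref{poly}) is a polynomial in $k$ of degree at most
$j\leq p-2$. Its constant term is
$$(j+1)\cdot[E':E_j]\cdot\int_{B_j}c_1(\LL_j^{-1})^j,$$
which is prime to $p$. The polynomial thus has at most $p-2$ roots
modulo $p$, and one of the values $k=1,\ldots,p-1$ satisfies (ii).
\epf

\begin{lm}
\label{main}
At least one of {\em (I)} and {\em (II)} holds.
\end{lm}
\bpf
Suppose both fail. Take the data of Lemma \ref{tower} for $j=p-1$, and
write $B,D,y,l,\LL$ for $B_j,A_j,y_j,l_j,\LL_j$. Let $g$ be the minimal
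polynomial (\ref{minpol}) of $y^p$. By Lemma \ref{alter}, we may replace
$B$ by a model of degree prime to $p$ over it on which the functions
$$r_i=g_i^p/g_p^i,\qquad 1\leq i\leq p-1,$$
are morphisms to $\proj^1$. Conditions (i) and (ii) are preserved.

View $l$ as a rational section of $\LL$. Then
$$\sigma_i=g_i\cdot l^{-i},\qquad 1\leq i\leq p-1,$$
is a rational section of $\LL^{-i}$. We first show that $\sigma_i$ is
regular at each rational point $q$. Write $l=\pi e$, where
$\pi\in F(B)^*$ and $e$ generates $\LL$ at $q$. The image of $e$ in the
local ring $L\otimes\oh_{B,q}$ is a unit. By (\ref{const}) and (i),
\begin{equation}
\label{unit}
g_p/\pi^p\in\oh_{B,q}^*.
\end{equation}
In the trivialization given by $e$, the section $\sigma_i$ is the
function $g_i/\pi^i$.

Since (I) fails, (a) shows that $D\otimes\Omega$ is a division algebra.
So $g$ is irreducible over $\Omega$. As $\Omega$ is henselian, all roots
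of $g$ have the same valuation, and $v(r_i)\geq 0$. The morphism $r_i$
therefore does not take the value $\infty$ at $q$, so
$r_i\in\oh_{B,q}$. By (\ref{unit}), $(g_i/\pi^i)^p\in\oh_{B,q}$. Since
$B$ is normal, $g_i/\pi^i$ is regular at $q$.

By (ii), the intersection number
$$\int_B\ \prod_{i=1}^{p-1}c_1(\LL^{-i})=
(p-1)!\int_B c_1(\LL^{-1})^{p-1}$$
is prime to $p$. Lemma \ref{zero} now gives a rational point $q$ at
which all the $\sigma_i$ vanish. Let $\Omega$ and $\pi$ be associated to
this point.

The minimal polynomial of $w=y^p/\pi$ over $\Omega$ is
$\pi^{-p}g(\pi T)$. It has integral coefficients, and its reduction is
$T^p-\beta$ for some $\beta\in F^*$. The reduction is separable, so it
is irreducible by Hensel's lemma. Hence, $\beta$ is not a $p$-th power
in $F$ or in $\Omega$. The element $w^p/\beta$ is a unit with residue
$1$ in the henselian field $\Omega(w)$. It therefore equals
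$\varepsilon^{p^2}$ for some $\varepsilon\in\Omega(w)$. In the field
$\Omega(y)$, we find
$$(y/\varepsilon)^{p^2}=\pi^pw^p/\varepsilon^{p^2}=\pi^p\beta.$$
The right side lies in $\Omega$ and is not a $p$-th power there. By
Kummer theory, $\Omega(y/\varepsilon)$ is a cyclic extension of $\Omega$
of degree $p^2$. It is a maximal subfield of $D\otimes\Omega$. By (a),
$D_q$ is a symbol algebra. Thus (I) holds, a contradiction.
\epf

In case (I), formula (\ref{reach}) is the required product. In case
(II), it expresses the class of $A$ as a product of at most $p$ symbols
of degree $p$. One of these may be written as a symbol of degree $p^2$
by (\ref{power}), and split symbols may be added. Algebras which are not
division algebras were treated in section \ref{special}. This completes
the proof of Theorem \ref{one}.

\section{\bf{Zero-Cycles}}
\label{cycles}

Let $\G$, $W$, and $X$ be as in Theorem \ref{two}. All fields in this
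section contain $\com$. Consider the central extension
$$1\rarr\mathbf{G}_m/\mu_d\rarr\G\rarr\PGL(p^2)\rarr 1.$$
Its connecting map sends an algebra to $d$ times its Brauer class. By
Hilbert's Theorem 90, the isomorphism classes of $\G$-torsors over a
field $K$ correspond to those of central simple $K$-algebras of degree
$p^2$ and exponent dividing $p$. Call such algebras {\em admissible}.

Let $D$ be admissible over $K$. The twist of $W$ by the corresponding
torsor is a nonempty open subset of a $K$-vector space. It maps to
$X_K$, and the images of its $K$-points are exactly the $K$-points of
$W/\G$ with fiber $D$. Two points of a vector space lie on a line, so
all these images have the same class
$$\langle D\rangle\in\CH_0(X_K).$$
This class is compatible with extension of $K$. Let $o$ be the class of
the split algebra. It is defined over $\com$ and has degree $1$.

The map $\CH_0(X_K)\rarr\CH_0(X_{K(t)})$ is surjective, by homotopy
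invariance and localization. The map
$\CH_0(X_K)\rarr\CH_0(X_{K((t))})$ is injective, since specialization
([F], 20.3) is a left inverse. These two facts give:

\begin{lm}
\label{family}
Let $D$ be admissible over $K(t)$, let $D'$ be admissible over $K$, and
let $t_0\in K$. If $D$ and $D'$ are isomorphic over $K((t-t_0))$, then
$\langle D'\rangle$ is the unique class in $\CH_0(X_K)$ with image
$\langle D\rangle$. \qed
\end{lm}

\begin{lm}
\label{easy}
Let $D$ be admissible over $K$. If $D$ is a symbol algebra or a tensor
product of two symbol algebras of degree $p$, then
$\langle D\rangle=o$.
\end{lm}
\bpf
Let $D=(a,b)_{p^2}$. By (\ref{power}), the algebra
$(a,b)_p\sim D^{\otimes p}$ is split. So $b$ is the norm of an element
$e\in K[T]/(T^p-a)$. Let $b(t)$ be the norm of $1+t(e-1)$. The algebra
$(a,b(t))_{p^2}$ is admissible over $K(t)$. It is split over $K((t))$
and isomorphic to $D$ over $K((t-1))$. If
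$D=(a,b)_p\otimes(a',b')_p$, the algebra
$$(a,\,1+t(b-1))_p\otimes(a',\,1+t(b'-1))_p$$
has the same properties. In both cases, apply Lemma \ref{family} at
$t_0=0$ and $t_0=1$.
\epf

\begin{lm}
\label{all}
$\langle A\rangle=o$ for every admissible algebra $A$ over every field
$K$.
\end{lm}
\bpf
Suppose first that $K=F$ is $p$-special. If $A$ is not a division
algebra, it is a symbol algebra and Lemma \ref{easy} applies. Otherwise,
let $A'$ be an algebra provided by Lemma \ref{main}, reached by a chain
$(E_j,A_j)$ of length $m$. By Lemma \ref{tw} and (\ref{reach}), the
algebras $A_j$ and $A'$ are admissible. By Lemmas \ref{tw} and
\ref{family} and induction, $\langle A_j\rangle$ is the image of
$\langle A\rangle$ for every $j$. Since
$A_m\otimes\Omega\cong A'\otimes\Omega$, the classes $\langle A\rangle$
and $\langle A'\rangle$ agree over $\Omega$. The field $\Omega$ is a
directed union of iterated Laurent series fields over $F$, so the
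classes agree over $F$. By Lemma \ref{easy}, $\langle A\rangle=o$.

Now let $K$ be arbitrary. The class $\langle A\rangle-o$ vanishes over
the $p$-special extension of $K$ constructed in section \ref{special}.
It therefore vanishes over a finite extension of degree prime to $p$. It
also vanishes over a splitting field of $A$ of degree dividing $p^2$. By
push-forward, it is killed by two relatively prime integers.
\epf

Since $X$ is smooth, $\CH_0(X_K)$ is generated by the closed points of
the dense open set $(W/\G)_K$. Such a point, with residue field $K'$, is
the push-forward of a $K'$-point of $W/\G$. By Lemma \ref{all}, its
class is $[K':K]\cdot o$. Hence, $\CH_0(X_K)=\Z\cdot o$, and Theorem
\ref{two} follows.

\end{document}
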